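\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{compl}{Complement}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\title{The error term in the degree growth of surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We expand the degrees of the iterates of a noninvertible meromorphic surface map as a finite exponential polynomial, with an error exponentially smaller than that of Boucksom, Favre and Jonsson. Such expansions exist for all K\"ahler classes on all blowups if and only if the map is not a toric map with irrational rotation number.
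\end{abstract}

\maketitle

\section*{Introduction}
Let $F$ be a dominant meromorphic selfmap of a compact K\"ahler surface $X$, of topological degree $\la_2$. For a K\"ahler class $\om$, put $\deg_\om(F^n)=(F^{n*}\om\cdot\om)$ and $\la_1=\lim\deg_\om(F^n)^{1/n}$. Boucksom, Favre and Jonsson~\cite{BFJ} proved that if $\la_1^2>\la_2$, then
\begin{equation}\label{e:BFJ}
\deg_\om(F^n)=b\la_1^n+O(\la_2^{n/2}),\qquad b>0.
\end{equation}
We determine exactly when the expansion can be continued past the order $\la_2^{n/2}$.

Let $\Omega_0=dx\wedge dy/xy$. A rational map of $\P^2$ with $F^*\Omega_0=\la_2\Omega_0$ acts on the plane $\R^2$ of monomial valuations by a piecewise linear homeomorphism $\tau$, its \emph{tropicalization} (see~\cite{DL} and \S\ref{s:toric}). We call a map \emph{irrational toric} if it is bimeromorphically conjugate to such a map for which $\tau$ has no periodic ray.

\begin{mainthm}
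Assume that $\la_2>1$. The following are equivalent.
\begin{itemize}
\item[(i)] $F$ is not irrational toric.
\item[(ii)] For every K\"ahler class $\om$ on $X$ or on a blowup of $X$, there are a number $\rho<\sqrt{\la_2}$, finitely many $\mu_j\in\C$ and polynomials $P_j$ such that
\[
\deg_\om(F^n)=\sum_jP_j(n)\mu_j^n+O(\rho^n).
\]
\end{itemize}
When $\la_1^2>\la_2$, the expansion in \emph{(ii)} can be taken of the form
\[
\deg_\om(F^n)=b\la_1^n+\sum_jb_j\mu_j^n+O(\rho^n),\qquad |\mu_j|=\sqrt{\la_2}>\rho .
\]
\end{mainthm}

The middle sum cannot be omitted. On the square of an elliptic curve, $(x,y)\mapsto(2x+y,y)$ has $\la_1=\la_2=4$, and its degrees for the normalized product class are $4^n-2^n+1$.

The length of the expansion can also be estimated by ramification. For $X$ projective, let $e(F)\le\la_2$ be the largest ramification index of $\C(X)/F^*\C(X)$ at a valuation of rational rank two, and set $e_\infty=\lim e(F^n)^{1/n}$.

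\begin{compl}
If $X$ is projective and $\la_2>1$, then for every $\rho>\sqrt{e_\infty}$ the sequence $\deg_\om(F^n)$ is an exponential polynomial up to $O(\rho^n)$.
\end{compl}

When $\la_2=1$, the degrees on a suitable model satisfy a linear recurrence, by Diller and Favre~\cite{DF}. For noninvertible maps this can fail, even when $\la_1^2>\la_2$: Bell, Diller and Jonsson~\cite{BDJ} found examples with $\la_1$ transcendental. Their maps are irrational toric, as are the nonstabilizable monomial maps of Favre~\cite{Fa}. This class is studied in~\cite{DL,DR}, and natural boundaries for degree series are obtained in~\cite{Ng}. Maps without a stable model also occur among skew products~\cite{Bi}.

The estimate~\eqref{e:BFJ} was extended to higher dimension by Dang and Favre~\cite{DaF}, and to every codimension by Hu~\cite{Hu}. For surfaces these results stop at $\la_2^{n/2}$, and Hu observes that the corresponding radius of meromorphy of $\sum\deg_\om(F^n)z^n$ is optimal in general. The Main Theorem shows that irrational toric maps are the only obstruction. It also applies when $\la_1^2=\la_2$.

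Our starting point is that the action of $F$ on classes is a finite rank perturbation of its action on divisors. This generalizes a recursion in~\cite{BDJ} and resembles Milnor--Thurston kneading theory. It reduces the problem to orbits of divisorial valuations. We study these by ergodic theory on the set of valuations of log discrepancy at most one, whose compactness comes from~\cite{JM}.

A fast orbit is either attracted to a cycle, as in the local theory of~\cite{FJ2,GR}, or it produces a non-atomic, totally ramified invariant measure. The main difficulty is to prove that such a measure lives on a finite graph. For this we use the spectral theorem of~\cite{BFJ}. An argument in the style of Denjoy then shows that the support consists of circles, and these give the invariant two-form.

There are four sections. The first collects background. The second treats orbits of valuations, and the third classifies the exceptional measures. The Main Theorem is proved in the fourth.

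\smallskip
\noindent\emph{Remark on the setting}. Characteristic zero is used throughout. We write $d=\la_2$ and always assume $d>1$.

\section{Classes and valuations}

\subsection{Primes, divisors and classes}\label{s:classes}
A \emph{model} is a smooth blowup of $X$. A \emph{prime} is an irreducible curve on a model, identified with its strict transforms. It is either \emph{exceptional} or a \emph{curve of $X$}. A \emph{divisor} is an $\R$-divisor on a model, identified with its pullbacks. A valuation $v$ takes a value $v(D)$ on each divisor, and $(Fv)(D)=v(F^*D)$. For a prime $E$ we write $F\ord_E=r(F,E)\ord_{F(E)}$.

Let $A$ be the log discrepancy on $X$, and let $R=K_X-F^*K_X$ be the divisor defined by the Jacobian. We have the Jacobian formula and Izumi's inequality (see~\cite{FJ2,JM}):
\begin{equation}\label{e:jac}
A(Fv)=A(v)+v(R),\qquad |v(D)|\le M_D\,A(v).
\end{equation}

The space of Cartier classes of~\cite{BFJ} is the direct sum of $H^{1,1}_\R(X)$ and the space of exceptional divisors. The latter has a basis, orthonormal for minus the intersection form, consisting of the total transforms of the exceptional curves of point blowups. This defines $\ell^1$ and $\ell^2$ norms. By~\cite[Corollary~3.6]{BFJ}, if $\la_1^2>d$ there are nonzero nef $\ell^2$ classes $\theta^*,\theta_*$ such that, in $\ell^2$ norm,
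\begin{equation}\label{e:spec}
\begin{aligned}
F^{n*}\beta&=\la_1^n(\beta\cdot\theta_*)\theta^*+O(d^{n/2}),\\
F^n_*\beta&=\la_1^n(\beta\cdot\theta^*)\theta_*+O(d^{n/2}).
\end{aligned}
\end{equation}

From here to the end of Section~\ref{s:neutral}, $X$ is projective over a \emph{countable} algebraically closed field $\kk\subset\C$, and $K=\kk(X)$. Classes are numerical classes; \eqref{e:spec} remains valid in this setting~\cite{BFJ}.

\begin{lem}\label{l:l1}
If $\la_1>d$, then \eqref{e:spec} holds in $\ell^1$ norm with error $O(d^n)$.
\end{lem}
\begin{proof}
By linearity we may take $\beta$ integral. Put $\gamma=F^*\beta-\la_1\beta$, so that $\|F^{n*}\gamma\|_2=O(d^{n/2})$. If a coordinate vanishes for $F^{n*}\beta$ but not for $F^{(n+1)*}\beta$, it has modulus at least one for $F^{n*}\gamma$. There are $O(d^n)$ such coordinates. Hence $F^{n*}\beta$ and $F^{n*}\gamma$ have $O(d^n)$ nonzero coordinates. By Cauchy--Schwarz, $\|F^{n*}\gamma\|_1=O(d^n)$. Now sum the increments of $\la_1^{-n}F^{n*}\beta$. The proof for $F_*$ is the same.
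\end{proof}

For a curve $C$ of $X$, let $(C\cdot\beta)$ denote the intersection of $\beta$ with the \emph{strict} transform of $C$ on a model carrying $\beta$. This form is continuous in $\ell^1$, since the multiplicities of $C$ are bounded. Thus, if $\la_1>d$, the number $(C\cdot\theta_*)$ is defined. It is the decreasing limit of $(\tilde C\cdot\theta_*)$, where $\tilde C$ is the class of the strict transform on higher and higher models. The same holds for $\theta^*$.

\subsection{Points and places}
A \emph{point} $p$ is a closed point of a model, identified with its local ring $\cO_p$. By Abhyankar's factorization theorem, every two-dimensional regular local ring with fraction field $K$ that dominates a local ring of $X$ is a point. Let $U(p)$ be the set of Krull valuations centered at $p$. Two such sets are nested or disjoint. They are open and closed in the constructible topology, for which the space of Krull valuations is compact and $F$ is continuous. A valuation that is neither trivial nor divisorial has an infinite sequence of successive centers, which determines it.

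A \emph{place} $(E,x)$ is a prime with a point of its normalization, viewed as a valuation of rank two. A nontrivial real valuation with $A<\infty$ is divisorial, irrational or infinitely singular~\cite{FJ1}.

Let $\xi$ be irrational or a place. At a deep center, $\xi$ is monomial, and any given rational function is a Laurent monomial times a unit. Absorbing units into the coordinates gives the usual normal form:
\begin{itemize}
\item[(M)] In formal coordinates at suitable deep centers of $\xi$ and $F\xi$, the map $F$ is monomial. Its determinant is $\pm e(F,\xi)$, where $e(F,\xi)$ is the ramification index. For a place of $E=\{y=0\}$ the map is $(x^k,x^jy^r)$, with $r=r(F,E)$.
\end{itemize}
The monomial valuations at the deep centers of a place form a germ of segment, which we call its \emph{ray}.

\subsection{Trees}
For a closed point $x\in X$, let $\cV_x$ be the valuative tree~\cite{FJ1}, normalized by $w(\fm_x)=1$. Write $\alpha$ for skewness and $d_\alpha$ for the associated tree metric. An irreducible formal germ $g$ of multiplicity $m$ defines an end $v_g$, and $w(g)=m\,\alpha(w\wedge v_g)$. Along a segment of monomial valuations $w$ with weights $(s,t)$,
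\begin{equation}\label{e:area}
|d\alpha|=|s\,dt-t\,ds|/w(\fm_x)^2 .
\end{equation}
The same formula holds in the relative tree, where $\fm_x$ is replaced by the equation of a smooth germ. For $p$ above $x$, the set $U(p)$ defines a connected open subset of $\cV_x$. Its boundary consists of the at most two exceptional primes through $p$. Places of curves of $X$ through $x$ are identified with ends of $\cV_x$.

\subsection{Solitary valuations}
Call $w$ \emph{solitary} if it is the only preimage of $Fw$. If $w$ is irrational or a place, this means $e(F,w)=d$. By the approximation theorem, a real valuation is solitary if and only if
\begin{equation}\label{e:norm}
d\,w(f)=w(N_{K/F^*K}f)\quad\text{for all }f\in K^*.
\end{equation}
This condition is closed under pointwise limits. We also note:
\begin{itemize}
\item[(S)] If $F$ has the form $(x^r,y)$ at $p$ and $U(p)$ contains a solitary valuation, then $r=d$.
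\end{itemize}
Indeed, $\cO_p$ is then the only local ring above $F(p)$ in the normalization.

\section{Orbits of valuations}

\subsection{A compact dynamical system}
Let $B$ be the set of real valuations with $A\le1$, including the trivial one. It is compact and metrizable for pointwise convergence, by \eqref{e:jac} and the lower semicontinuity of $A$~\cite{JM}. The function
\[
a(w)=1+w(R)=1-A(w)+A(Fw)
\]
is continuous and positive on $B$. Set $\hat Fw=Fw/a(w)$. Then
\begin{equation}\label{e:defect}
1-A(\hat Fw)=(1-A(w))/a(w),
\end{equation}
so $\hat F$ is a continuous selfmap of $B$. If $A(w)=1$, then $A(F^nw)=\prod_{i<n}a(\hat F^iw)$.

For an invariant probability measure $\nu$, put $\chi(\nu)=\int\log a\,d\nu$. We call $\nu$ \emph{neutral} if it is ergodic and non-atomic, is carried by solitary valuations with $A=1$, and satisfies $2\chi(\nu)=\log d$. For a divisorial valuation $v$, put $\chi(v)=\limsup\frac1n\log A(F^nv)$.

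\begin{thm}\label{t:orbit}
Let $v$ be divisorial. Suppose that for some divisor $D$ the sequence $F^nv(D)$ satisfies no linear recurrence. Then $2\chi(v)\le\log e_\infty\le\log d$. If $2\chi(v)=\log d$, there exists a neutral measure.
\end{thm}
\begin{proof}
Suppose $2\chi(v)>\log e_\infty$ or $2\chi(v)=\log d$. Take a suitable limit of empirical measures along the orbit of $v/A(v)$, and then an ergodic component. This gives an ergodic $\nu$ on the $\omega$-limit set with $\chi(\nu)\ge\chi(v)>0$. By \eqref{e:defect} and recurrence, $A=1$ almost everywhere. Proposition~\ref{p:periodic} below shows that $\nu$ is non-atomic, and Proposition~\ref{p:exponent} concludes.
\end{proof}

\subsection{Non-atomic measures}
Fix a very ample divisor on $X$, and let $\deg f$ be the degree of the divisor of zeros of $f\in K\setminus\kk$. For a homomorphism $h:K^*/\kk^*\to\R$, set $\|h\|=\sup|h(f)|/\deg f$. This is finite on $B$, because $w(g)\le A(w)\operatorname{mult}_xg$ for $g$ regular at a point $x$ of the center of $w$. Since $\deg F^*f\le M\deg f$, the operator $F$ is bounded. Define a distance on nontrivial valuations up to scale by
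\[
\delta(w,w')=\bigl\|\,w/\|w\|-w'/\|w'\|\,\bigr\|.
\]
Then
\begin{equation}\label{e:lip}
\delta(Fw,Fw')\le2M\frac{\|w\|}{\|Fw\|}\,\delta(w,w').
\end{equation}

\begin{lem}\label{l:dist}
Let $\xi\in B$ be centered at a closed point $x\in X$. Every $w\in B$ that is $\delta$-close to $\xi$ is centered at $x$. For such $w$, the quantities $\delta(w,\xi)$ and $d_\alpha(w,\xi)$ are comparable, with constants depending only on $\xi$.
\end{lem}
\begin{proof}
Evaluate on generators of an affine coordinate ring that vanish at $x$. This shows that $w$ is centered at $x$, and that $\delta(w,\xi)\asymp\|w-\xi\|$ once both are normalized in $\cV_x$. The formula for $w(g)$ gives $\|w-\xi\|\le2d_\alpha(w,\xi)$.

Conversely, let $u=w\wedge\xi$ and $N=\alpha(\xi)+1$. Take a quasimonomial $u'>u$ lying below $w$ or $\xi$, with $\alpha(u')<N$. Choose an irreducible germ $g$, of multiplicity $m$, with $v_g\ge u'$. Truncate it at order $\lceil mN\rceil$ in fixed algebraic coordinates. The result is a rational function of degree $O(mN)$. One of $w,\xi$ takes the value $m\alpha(u)$ on it, and the other a value at least $m\alpha(u')$. Hence $\alpha(u')-\alpha(u)=O(\|w-\xi\|)$, which proves the other inequality.
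\end{proof}

In particular $\delta$ is separable, the divisorial valuations being countable up to scale and dense. The next statement is an analogue of the nonnegativity of Lyapunov exponents in one-dimensional dynamics.

\begin{prop}\label{p:exponent}
Let $\nu$ be ergodic, non-atomic and carried by $\{A=1\}$. Then $2\chi(\nu)\le\log e_\infty$. If $2\chi(\nu)=\log d$, then $\nu$ is neutral.
\end{prop}
\begin{proof}
Almost every $\xi$ is non-divisorial. Put
\[
\ell_{n,t}(\xi)=\sup_{0<\delta(w,\xi)<t}\frac{\delta(F^nw,F^n\xi)}{\delta(w,\xi)},\qquad\ell_n=\lim_{t\to0}\ell_{n,t}.
\]
The function $\log(\|Fw\|/\|w\|)-\log a(w)$ is a coboundary that is bounded above, hence is integrable. By \eqref{e:lip}, $\log^+\ell_{n,t}$ is integrable.

Let $e_n(\xi)$ be the upper limit of $e(F^n,w)$ as irrational valuations $w$ tend to $\xi$. By (M) and compactness, a segment of quasimonomial valuations splits into finitely many pieces on which $F^n$ is monomial. By \eqref{e:area}, $F^n$ multiplies $d\alpha$ on each piece by $e(F^n,w)(w(\fm)/F^nw(\fm'))^2$, where $\fm,\fm'$ are the ideals of the centers on $X$. Lemma~\ref{l:dist} therefore gives
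\[
\ell_n(\xi)\le M(\xi)M(\hat F^n\xi)\,e_n(\xi)/A(F^n\xi)^2
\]
for a finite measurable function $M$. We have $e_n(\xi)\le e(F^n)$. By \eqref{e:norm} we also have $e_n(\xi)\le d^{n-m}(d-1)^m$ if $m$ of the valuations $F^i\xi$, $i<n$, are not solitary.

If the proposition fails, it follows by recurrence that $\liminf\frac1n\log\ell_n<0$ almost everywhere. The sequence $\log\ell_n$ is subadditive. Kingman's theorem and monotone convergence give $N,t$ with $\int\log\ell_{N,t}\,d\nu<0$. By Birkhoff's theorem for $\hat F^N$, there is a set of $\xi$ of positive measure for which
\[
\delta(F^{nN}w,F^{nN}\xi)\to0
\]
for all $w$ in some ball around $\xi$. By separability, almost all of these balls have positive measure. But recurrence for $\nu\times\nu$ shows that almost no pair of distinct points is asymptotic. So $\nu$ has an atom, a contradiction.
\end{proof}

\subsection{Periodic valuations}
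\begin{prop}\label{p:periodic}
Let $v$ be divisorial, and suppose that $F^nv/A(F^nv)$ accumulates at $\xi$, where $A(\xi)=1$ and $F^k\xi=c\xi$. If $c^2>e_\infty^k$ or $c^2=d^k$, then $F^nv(D)$ satisfies a linear recurrence for every divisor $D$.
\end{prop}
\begin{proof}
We may replace $F$ by an iterate and $v$ by an image. So assume $k=1$, and either $c^2>e(F)$ or $c^2=d$. In both cases $c>1$ and $c^2\ge e(F)$. Write $v_n=F^nv$.

\emph{Suppose $\xi$ is irrational}, monomial in coordinates $x,y$ at a point $p$. Consider valuations $w\in U(p)$ whose weight vector $(w(x),w(y))$ lies in a small cone around that of $\xi$. On these, $F$ acts on weight vectors by an integer matrix with eigenvalues $c,c'$, where $|cc'|\le e(F)\le c^2$.

If $|c'|=c$, the square of the matrix is scalar, since the eigenvector for $c$ has irrational slope. The slope of $v_n$ is then eventually periodic and rational, so it cannot accumulate at the slope of $\xi$. Hence $|c'|<c$, and the slope of $v_n$ converges to that of $\xi$. On a small enough cone $w(D)$ is linear in the weights, which gives the recurrence.

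\emph{Suppose $\xi$ is infinitely singular}, and normalize it in $\cV_x$. Any given divisor is a multiple of $E$ at all sufficiently deep centers of $\xi$ that lie on a single exceptional prime $E$. For a suitable such center $p$, we thus have $w(R)=\xi(R)$ and $Fw(\fm_x)=c$ on $U(p)\subset\cV_x$. The map $w\mapsto Fw/c$ preserves the order on $U(p)$, and by \eqref{e:jac} it divides $A(\xi)-A(w)$ by $c$. So it attracts to $\xi$ all valuations above any fixed $w<\xi$ in $U(p)$. For large $n$ we obtain $v_n(D)=\xi(D)v_n(\fm_x)$ and $v_{n+1}(\fm_x)=c\,v_n(\fm_x)$.

\emph{Suppose $\xi$ is divisorial}, given by a smooth curve $E$ on a fixed model. Then $c=r(F,E)$, and $F$ induces a selfmap $g$ of $E$. We may assume that no $v_n$ is proportional to $\xi$. For $w$ centered at $x\in E$, put $s(w)=w(\fm_x)/w(E)$. Since $A(w)\ge A(E)w(E)+w(\fm_x)$, a subsequence of $(v_n)$ is centered on $E$ and satisfies $s(v_n)\to0$.

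For $s(w)$ small, uniformly in $x$, we have
\[
w(D)=\ord_E(D)\,w(E)+j_x(D)\,w(\fm_x),
\]
where $j_x(D)=0$ for all but finitely many $x$. Moreover $Fw$ is centered at $g(x)$, and
\[
Fw(E)=c\,w(E)+j_x\,w(\fm_x),\qquad Fw(\fm_{g(x)})=k_x\,w(\fm_x).
\]
Here $j_x=j_x(F^*E)$ and $k_x$ is the local degree of $g$. It suffices to prove that the whole sequence is eventually centered on $E$, with $s(v_n)\to0$. The centers are then either preperiodic, or eventually avoid the finitely many special points, and in both cases these formulas give a recurrence.

We have $s(Fw)=k_xs/(c+j_xs)$, and $k_x\le c$ because $ck_x\le e(F)$. If $k_x<c$ for all $x$, we are done. Otherwise $d=c^2$ and $\deg g=c$. After passing to an iterate, each point with $k_x=c$ is fixed by $g$, hence totally invariant. The remaining points form an invariant set on which small values of $s$ are contracted. So we may assume that our subsequence is centered at one point $x$ with $k_x=c$.

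At this point $1/s(Fw)=1/s(w)+j_x/c$. If $j_x>0$, we are done. If $j_x=0$, then $s(v_n)$ is eventually a positive constant, which is absurd. Finally let $j_x<0$. The place $(E,x)$ is solitary, and it is the intersection of the sets $U(p)$ over its centers $p$. By compactness in the constructible topology, if $Fw$ is centered at $x$ with $s(Fw)$ small, then so is $w$, with $s(w)$ small. The formula then gives $s(w)<s(Fw)$. Going backwards from the subsequence, we find that $s(v_0)$ is arbitrarily small, which is again absurd.
\end{proof}

\section{Neutral measures}\label{s:neutral}
\begin{thm}\label{t:neutral}
If $X$ has Kodaira dimension $-\infty$ and $F$ has a neutral measure, then $F$ is irrational toric.
\end{thm}

Fix a neutral measure $\nu$, viewed as a measure on valuations up to equivalence. Almost everywhere,
\begin{equation}\label{e:growth}
A(F^nw)=d^{\,n/2+o(n)},\qquad\text{hence}\qquad F^nw(D)=o(d^n).
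\end{equation}
Blowing up $X$ changes $A$ by a bounded factor, so we are free to do this. Since almost every valuation is solitary, both images and preimages under $F$ preserve measure.

The \emph{mass} of a point $p$ is $\nu(U(p))$. A point is \emph{charged} if its mass is positive, and a place is charged if all its centers are. Only finitely many points have mass at least $\eps>0$, since an infinite nested sequence of them would give an atom.

\subsection{Choice of models}
Call a prime \emph{idle} if it belongs to a sequence $(Q_n)_{n\in\Z}$ of distinct solitary primes with $F\ord_{Q_n}=\ord_{Q_{n+1}}$, all but finitely many of which are curves of $X$. If such a sequence has an exceptional member, it contains a curve contracted by $F$. So only finitely many idle primes are exceptional. After blowing up $X$, we assume that none is.

Let $\Delta_0$ be the union of the finitely many curves of $X$ of the form $F(E)$, with $E$ exceptional or $r(F,E)>1$. Choose a model $X''$ that contains $F(C)$ for every curve $C$ of $X$, and on which $\Delta_0$ and the exceptional curves form a simple normal crossing (snc) divisor $\Delta''$. Let $h:Y\to X''$ be the normalization in the field extension given by $F$. Then $Y$ dominates $X$, and $h$ is \'etale outside $\Delta''$. The divisor $\Delta'=h^{-1}(\Delta'')$ contains all exceptional primes of $Y$.

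Choose a model $Z$ dominating $Y$ and $X''$, on which $\Delta'$, $\Delta''$ and the exceptional curves form an snc divisor $\Delta$. By construction, \emph{no component of $\Delta$ is idle}. Let $\Gamma$ be its dual graph, realized as a set of monomial valuations. By the ramification formula, $\Gamma$ contains the preimage under $F$ of the dual graph of $\Delta''$.

The \emph{branches} of $\Delta$, $\Delta'$ or $\Delta''$ at a point are those of the total transform. A point over $Z$ is \emph{free} if $\Delta$ has exactly one branch there; then $U(p)$ is disjoint from $\Gamma$. Only finitely many points do not lie over $Z$. Fix $\eps_0>0$ such that all charged points of mass less than $\eps_0$ do.

Let $p$ be a charged point over $Z$, with center $y\in Y$. Since $U(p)$ contains a solitary valuation, $y$ is the only point above $h(y)$. In particular $y\in\Delta'$. Likewise $U(p)$ contains the image of a solitary valuation, so $p$ lies over $\Delta''$. Thus every exceptional prime through $p$ is a branch of both $\Delta'$ and $\Delta''$.

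By Abhyankar's lemma, $\hat\cO_y/\hat\cO_{h(y)}$ is a toric Galois cover. Its group $G$ has order $d$ and preserves each branch of $\Delta'$. The fibers of $F$ on $U(y)$ are the $G$-orbits. Now $G$ acts on the minimal resolution of $y$ and fixes every solitary valuation. It therefore fixes their successive centers, and in particular it fixes $p$.

\begin{lem}\label{l:charged}\leavevmode
\begin{itemize}
\item[(a)] A charged place and its prime are solitary. The image and the preimage of a charged place are charged.
\item[(b)] On any given model, a prime contains only finitely many charged points.
\end{itemize}
\end{lem}
\begin{proof}
(a) The group $G$ fixes all deep centers of the place, hence the place itself. So the place is solitary, and hence so is its prime. The charged places are the places in the support of $\nu$ for the constructible topology, and $F$ maps this support onto itself.

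(b) Suppose $E$ contains infinitely many. Applying (S) to $F^n$ at a general one gives $r(F^n,E)=d^n$ for all $n$. Take a charged $p\in E$ of mass less than $\eps_0$. The group $G$ fixes $E$ pointwise, so it acts at $p$ by reflections. The quotient is a smooth point $F(p)\in F(E)$ of the same mass, and we can repeat the argument. Since finitely many points have this mass, we reach a periodic point. Let $k$ be its period and $x$ a local equation of the ramification curve of $F^k$ there. Then $F^{kn}w(x)=d^{kn}w(x)>0$ on a set of positive measure, contradicting \eqref{e:growth}.
\end{proof}

\subsection{Chains of points}
Let $p$ be a charged point over $X''$ at which $\Delta''$ has one branch, for instance a charged free point. The normalization of $\cO_p$ under $F$ is local and is ramified only along a smooth curve. It is therefore a point $p_{-1}$, at which $\Delta'$ has one branch $\{x=0\}$ and $F=(x^d,y)$. We have $U(p_{-1})=F^{-1}U(p)$. If $p_{-1}$ is free, we can form $p_{-2}$, and so on.

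A \emph{boundary place} is a place $(C,x)$, where $C\subset\Delta$ is a curve of $X$ and $x$ is a node of $\Delta$. There are finitely many.

\begin{lem}\label{l:chain}
If $p$ as above has mass less than $\eps_0$, there is $l\ge1$ such that $p_{-1},\dots,p_{-l+1}$ are free and $p_{-l}$ is a center of a boundary place.
\end{lem}
\begin{proof}
All $p_{-j}$ have the same mass, so they lie over $Z$. If all were free, one would be periodic, contradicting \eqref{e:growth} as in the last proof. At the first one that is not free, $\Delta$ has a second branch which is not a branch of $\Delta'$. This branch is a curve of $X$.
\end{proof}

We call $l$ the \emph{length} of $p$. The points of the chain $p,\dots,p_{-l}$ are distinct.

\begin{prop}\label{p:finite}
The lengths of the charged free points of mass less than $\eps_0$ are bounded. Consequently $\nu$ is carried by the dual graph of an snc divisor on some model.
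\end{prop}

To see the consequence, suppose the lengths are at most $l_0$. Then all but finitely many charged free points are centers of the finitely many places $F^j\eta$, with $\eta$ a boundary place and $j\le l_0$. So almost every valuation outside $\Gamma$ has a last free center $p$. It lies on the segment joining the branch of $\Delta$ at $p$ to the exceptional prime of the blowup of $p$. All but finitely many of these segments lie on the rays of the places $F^j\eta$, so they fit into one dual graph.

\subsection{Proof of Proposition~\ref{p:finite}}
Suppose the lengths are unbounded. We construct a curve $C$ with a wandering forward orbit and a curve $C'$ with a wandering backward orbit. We then show that these orbits must meet more often than is possible.

\smallskip
\noindent\emph{Step 1: the curve $C$.}
Arbitrarily long chains end at centers of one boundary place $\eta=(C,x)$. Their masses are positive and tend to zero, so $\eta$ is charged. Put $\eta_j=F^j\eta$ and $C_j=F^j(C)$. For $j\ge1$, the prime $C_j$ passes through a free point of such a chain and is not the branch of $\Delta$ there. So $C_j$ is a curve of $X$ not contained in $\Delta$. It follows that $r(F^j,C)=1$. By Lemma~\ref{l:charged}, each map $C_j\to C_{j+1}$ has degree $d$ and is totally ramified at $\eta_j$.

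Let $z_j$ be the first free center of $\eta_j$, and set
\[
W_l=\{w: F^{j-1}w\in U(z_j)\text{ for }1\le j\le l\}.
\]
We obtain $W_l$ from $U(z_l)$ by alternately pulling back and intersecting with $U(z_j)$. Over $z_j$, the divisors $\Delta$, $\Delta'$ and $\Delta''$ have the same branches. Hence each stage is $U(p)$ for a free center $p$ of $\eta_j$. In particular $W_l=U(p_l)$ for a free center $p_l$ of $\eta_1$.

Suppose $p$ is free, with branch $\{x=0\}$, and $U(p)\subset W_l$. By induction on $j\le l$, the map $F^j$ sends every other curve through $p$, without ramification, to a curve of $X$ not contained in $\Delta''$. Therefore:
\begin{itemize}
\item[($*$)] If $j\le l$ and $F^jU(p)\subset U(q)$, where $\Delta''$ has one branch $\{x_q=0\}$ at $q$, then $F^{j*}x_q$ and the Jacobian of $F^j:p\to q$ are powers of $x$ times units.
\end{itemize}

The sequence $p_l$ is not eventually constant. If it were eventually equal to $p$, we could apply ($*$) with $q=z_{j+1}$ for every $j$. Restrict $F^{j*}x_q=x^m\cdot\text{unit}$ to $C_1$. Total ramification shows that $m$ is at least a fixed positive multiple of $d^j$, contradicting \eqref{e:growth}.

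From now on let $l$ range over the large integers with $p_l\ne p_{l-1}$. For these, $p_l=(z_l)_{-l+1}$, and the mass of $z_l$ tends to zero. Let $E_l\in\Gamma$ be the branch of $\Delta$ at $z_l$.

\smallskip
\noindent\emph{Step 2: $E_l$ arises by blowing up a point with only one branch of $\Delta''$.}
Let $q$ be the first center of $\eta_l$ over $X''$ at which $\Delta''$ has one branch. The branch of $\Delta'$ at $q_{-1}$ belongs to $\Gamma$, so $q_{-1}$ cannot come strictly after $z_{l-1}$. Thus $FU(z_{l-1})\subset U(q)$.

Let $p$ be the center of $\eta_1$ preceding $p_l$. It is free and $U(p)\subset W_{l-1}$. Choose formal coordinates at $p$ with $\Delta=\{x=0\}$ and $C_1=\{y=0\}$. Let $w_t$ be the monomial valuation with weights $(1,t)$, and put $\psi=F^{l-1}$. Then $\psi w_1=d^{l-1}\ord_{E_l}$.

Work in the relative tree at $q$, normalized by $x_q$. By ($*$), $\psi w_t(x_q)=m$ is constant, and the log discrepancy of $\psi w_t/m$ is affine in $t$ with slope $1/m$. Since $\psi$ has ramification $d^{l-1}$ at $w_1$, its determinant in (M) is $\pm d^{l-1}$ on both sides of $t=1$. By \eqref{e:area}, $|d\alpha|=d^{l-1}m^{-2}|dt|$ near $t=1$. So the path $\psi w_t$ reaches $E_l$ from the root and leaves towards $z_l$, and $dA/d\alpha$ is the same on the two sides.

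Write $b(E)=\ord_E(x_q)$, and take log discrepancies at $q$. On the segment between adjacent primes $E',E''$, the slope $dA/d\alpha$ equals $|A(E')b(E'')-A(E'')b(E')|$. It equals $b(E')=b(E'')$ if $E''$ comes from a point whose only branch is $E'$, and it is unchanged when a node is blown up. So it never exceeds $\min(b(E'),b(E''))$.

The slope from $E_l$ towards $z_l$ is thus $b(E_l)$. If $E_l$ came from a node $E'\cap E''$, the slope towards the root would be less than $b(E')+b(E'')=b(E_l)$. This proves the claim.

\smallskip
\noindent\emph{Step 3: the curve $C'$.}
By Lemma~\ref{l:charged}(b), each prime equals $E_l$ for only finitely many $l$. So for large $l$, $E_l$ comes from a point with two branches of $\Delta$. By Step~2, one of them is a curve of $X$ not contained in $\Delta''$. After passing to a subsequence, there is a boundary place $\eta'=(C',x')$ with $C'\not\subset\Delta''$ such that $E_l=E'_{s}$, with $s=s(l)\to\infty$. Here $E'_s$ is the prime obtained by blowing up the $s$th center of $\eta'$.

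Call $s$ a \emph{fork} if $E'_s$ contains a charged free point. There are infinitely many forks, so $\eta'$ is charged. Let $(\eta'_n)_{n\in\Z}$ be its orbit, with primes $C'_n$.

Write $F^n=(x^k,x^jy^r)$ at $\eta'$, so $kr=d^n$. For large $s$, $E'_s$ has weights $(1,s-s_0)$ with $s_0$ fixed. If $s$ is a large fork, (S) gives $\gcd(k,j+r(s-s_0))=d^n$. Therefore
\begin{equation}\label{e:fork}
r(F^n,C')=1,\quad\text{and all large forks are congruent modulo }d^n.
\end{equation}

We claim that for $j\ge1$, $C'_{-j}$ is a curve of $X$ not contained in $\Delta$, and $r(F,C'_{-j})=1$. By induction, $C'_{-j+1}$ is a curve of $X$ not contained in $\Delta''$. So $C'_{-j}$ is an unramified curve of $X$ not contained in $\Delta'$. The charged place $\eta'_{-j}$ is centered on $\Delta'$. If $C'_{-j}\subset\Delta$, its ray would thus lie in $\Gamma$. But for large $l$ this ray contains the preimage $F^{l-1-j}w_1$ of $E_l$, which lies in $U(z_{l-j})$. The claim follows.

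In particular the $C'_n$ are distinct. Since $C'$ is not idle and $F$ contracts only finitely many curves, \emph{$C'_n$ is exceptional for all large $n$.}

\smallskip
\noindent\emph{Step 4: $\la_1>d$, $(C\cdot\theta^*)>0$ and $(C'\cdot\theta_*)>0$.}
Let $L$ be ample on $X$. The curve $C_l\ne C'$ passes through the first $s(l)$ centers of $\eta'$. So $(C_l\cdot L)=d^{-l}(C\cdot F^{l*}L)$ is unbounded. If $\la_1\le d$, then $\deg_LF^l=O(d^l)$, using \eqref{e:spec} when $\la_1=d$. Hence $\la_1>d$, and Lemma~\ref{l:l1} gives $(C\cdot\theta^*)>0$.

Next let $s$ be a large fork, and let $p$ be the center of $\eta'$ on $E'_s$. By Lemma~\ref{l:chain}, some $p_{-n}$ is a center of a boundary place $\hat\eta$, with prime $\hat C$. The mass of $p$ is small and positive, so $\hat\eta$ is charged. At $p_{-n}$ we have $F^n=(x^{d^n},y)$. The germ $\hat C$ is smooth and transverse to $\{x=0\}$. Being solitary, it is invariant under the Galois group. Its image is therefore smooth and transverse to $E'_s$. This image differs from $C'$, because $C'_{-n}\not\subset\Delta$.

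Let $i\ge1$ be the intersection multiplicity of this image with $C'$ at $p$. Since $F^n\hat\eta$ is charged, $s+i$ is a fork. By \eqref{e:fork}, $i\to\infty$ as $s\to\infty$. The curves $\hat C$ and $C'_{-n}$ meet at $p_{-n}$ with multiplicity $d^ni$. Thus
\[
d^{-n}(C'_{-n}\cdot L)=d^{-n}(C'\cdot F^n_*L)
\]
is unbounded, and Lemma~\ref{l:l1} gives $(C'\cdot\theta_*)>0$.

\smallskip
\noindent\emph{Step 5: few places of $C$ come close to uncharged places of $C'$.}
Call a place of $C$ \emph{special} if only finitely many places of $C$ have the same image as it under some iterate. The images of a special place are eventually totally ramified for $C_j\to C_{j+1}$. The genus of $C_j$ is eventually constant, so by Riemann--Hurwitz these maps eventually have at most two totally ramified points. Hence there are finitely many special places. We claim that on every sufficiently high model the following holds.
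\begin{itemize}
\item[($**$)] If $\sigma$ is a place of $C$, and some $F^j\sigma$, $j\ge1$, has the same center as an uncharged place of $C'$, then $\sigma$ is special.
\end{itemize}

Let $Q$ lie in the support of $\nu$ in a tree $\cV_x$. A \emph{pocket} at $Q$ is a connected open set of measure zero whose boundary consists of $Q$ and at most one other point.

A given $u$ lies in pockets of at most two such points $Q$. Indeed, suppose it lies in pockets at $Q_1,Q_2,Q_3$. No pocket contains any $Q_i$. So the paths from $u$ to $Q_2$ and $Q_3$ both leave the first pocket through its second boundary point. These two paths therefore separate from each other strictly later than from $[u,Q_1]$. This cannot hold for all permutations of the indices.

By Lemma~\ref{l:charged}(b), finitely many trees $\cV_x$ have positive measure. In them, mark the finitely many points and ends defined by $\Delta$. For large $n$, $C'_n$ is a point of one of these trees, and it lies in the support because $\eta'_n$ is charged. Let $\cN_n$ be the union of the pockets at $C'_n$. There is $n_0$ such that $\cN_n\cup\{C'_n\}$ contains no marked point for $n\ge n_0$. We show that then
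\begin{equation}\label{e:pocket}
F^{-1}(\cN_{n+1})=\cN_n.
\end{equation}

Let $y\in Y$ be the center of $C'_n$. The sets $\cN_n$ and $\cN_{n+1}$ lie in the subtrees defined by $U(y)$ and $U(h(y))$, between which $F$ is the quotient by $G$. So the image of a pocket is a pocket. Conversely, let $W$ be a component of the preimage of a pocket. It has measure zero, and its boundary consists of $C'_n$ and of points of at most one other $G$-orbit. If that orbit has at most one point, $W$ is a pocket. Otherwise, note that the fixed set of $G$ is a subtree containing $C'_n$, the solitary valuations and the branches of $\Delta'$. Adding to $W$ its non-fixed boundary points, and everything beyond them, therefore gives a pocket. This proves \eqref{e:pocket}.

By Lemma~\ref{l:charged}(b), there is a model containing $C'_{n_0}$ on which every uncharged place of $C'_{n_0}$ has an uncharged center $p$. Each such $U(p)$ is a pocket. Take any model containing $C'$ from which $F^{n_0}$ is a morphism to this one. In the situation of ($**$), we get $F^{j+n_0}\sigma\in\cN_{n_0}$. By \eqref{e:pocket}, every place of $C_{j+n_0}$ having the same image under some iterate also lies in $\cN_{n_0}$. These places are centered at one point of $X$, so they are finite in number. This proves ($**$).

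\smallskip
\noindent\emph{Step 6: the contradiction.}
Let $N$ exceed the total number of special places of $C$ and charged places of $C'$. Neither $C$ nor $C'$ is preperiodic. So on all sufficiently high models, no valuation $w$ has both $w$ and $F^iw$ centered on the strict transform of $C$ for some $1\le i\le N$, and likewise for $C'$. To see this, make $C,\dots,C_N$ disjoint on one model and resolve the maps $F^i$ into it.

Fix such a model $X_1$. Let $L$ be very ample on $X_1$, with $L-\tilde C$ base point free. Let $X_2$ be another such model, satisfying ($**$), and let $\tilde C'$ be the strict transform of $C'$ on it. Let $Y_j$ be the normalized graph of $F^j:X_1\dashrightarrow X_2$, with projections $\pi_1,\pi_2$. We use Mumford's intersection numbers on $Y_j$. We have
\[
\pi_1^*\tilde C=C+D_1,\qquad\pi_2^*\tilde C'=C'_{-j}+D_2,
\]
where $D_i$ is effective and contracted by $\pi_i$. No curve is contracted by both projections, so $D_1\cdot D_2\ge0$. Using Lemma~\ref{l:l1},
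\begin{align*}
C\cdot D_2&\le\pi_1^*L\cdot D_2=(\tilde C'\cdot F^j_*L)-(C'\cdot F^j_*L)\\
&=\la_1^j(L\cdot\theta^*)\bigl((\tilde C'\cdot\theta_*)-(C'\cdot\theta_*)\bigr)+O(d^j),
\end{align*}
whereas
\[
C\cdot\pi_2^*\tilde C'\ge\la_1^j(C\cdot\theta^*)(C'\cdot\theta_*)+O(d^j).
\]
By Step~4, if $X_2$ is high enough, the second leading coefficient exceeds the first. Then $C$ meets $C'_{-j}$ on $Y_j$ for every large $j$.

An intersection point gives places $\sigma$ of $C$ and $\sigma'$ of $C'_{-j}$ with the same center on $X_1$, such that $F^j\sigma$ and $F^j\sigma'$ have the same center on $X_2$. According as $F^j\sigma'$ is charged or not, one of the following holds, the second by ($**$):
\begin{itemize}
\item for some charged place $\zeta$ of $C'$, the place $F^{-j}\zeta$ is centered on $\tilde C\subset X_1$;
\item for some special place $\sigma$ of $C$, the place $F^j\sigma$ is centered on $\tilde C'\subset X_2$.
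\end{itemize}
For each fixed $\zeta$ or $\sigma$, the corresponding integers $j$ are more than $N$ apart. Fewer than $N$ such sets cannot cover all large integers. This proves Proposition~\ref{p:finite}.\qed

\subsection{Circles}
Enlarge $\Gamma$ so that it carries $\nu$, and let $S\subset\Gamma$ be the support. By \eqref{e:norm}, all points of $S$ are solitary, so $F$ acts on $S$ as a homeomorphism.

\begin{prop}\label{p:circle}
The set $S$ is a finite union of disjoint circles and contains no periodic point.
\end{prop}
\begin{proof}
Call a germ of half-edge at a point of $S$ \emph{active} if all its representatives have positive measure. By (M), $F$ permutes the active germs and acts on each by a M\"obius map. If $F^k$ fixed an active germ, its short initial segments would be $F^k$-invariant up to null sets. They would have arbitrarily small positive measure, contradicting ergodicity. So $S$ has no periodic point. The finite invariant set of points with at least three active germs is therefore empty.

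Call the components of $\Gamma\setminus S$ \emph{gaps}. Let $\Lambda$ be the union of $S$ and the gaps of length less than $t$. By compactness, for small $t$ the set $\Lambda$ is a finite union of disjoint arcs and circles. Moreover $F$ and its inverse are injective piecewise M\"obius maps $\Lambda\to\Gamma$ that send gaps to gaps. In particular the logarithms of their absolute derivatives have bounded variation.

Suppose there are infinitely many gaps. None is periodic, and all but finitely many have an image and a preimage among the gaps. So some gap has an infinite forward or backward orbit in $\Lambda$. The two cases are symmetric. Let $J_n=F^nJ_0$, $n\ge0$, be such an orbit, with $|J_n|<t/2$ for all $n$.

Let $I_0\subset\Lambda$ be the shortest arc that extends $J_0$ by measure $\eps$ on each side. Then $|I_0\setminus J_0|\to0$ as $\eps\to0$. Put $I_k=F^kI_0$. Let $n$ be the first time at which either $I_n\not\subset\Lambda$, or $J_n$ is joined to an earlier $J_k$ by an arc of $\Lambda$ of measure less than $\eps$. Such a time exists because $\nu$ is finite.

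No point lies in more than three of $I_0,\dots,I_{n-1}$. So the distortion of $F^k$ on $I_0$, for $k\le n$, is bounded independently of $\eps$. For small $\eps$ we get
\[
|I_k\setminus J_k|<|J_k|\qquad(k\le n).
\]
Hence $|I_n|<t$, and $I_n\subset\Lambda$. Thus the second alternative holds, so $J_k\subset I_n\setminus J_n$ and $J_n\subset I_k\setminus J_k$. This gives $|J_k|<|J_n|<|J_k|$, which is absurd.

So $S$ is a finite union of disjoint arcs and circles. There are no arcs, because their endpoints would be periodic.
\end{proof}

\subsection{The invariant two-form}
\begin{proof}[Proof of Theorem~\ref{t:neutral}]
Let $F^m$ preserve each circle of $S$, and let $S_1$ be one of them. Then $F^{-m}S_1=S_1$. On a suitable model, again denoted $Z$, the circle $S_1$ is the dual graph of a cycle $D$ of smooth curves. All but finitely many primes in $S_1$ are rational, and none is periodic. By L\"uroth's theorem, all are rational. A ruled surface over a curve of positive genus contains no cycle of rational curves, so $Z$ is rational.

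By adjunction, $H^0(K_Z+D)\simeq H^0(\om_D)$ is spanned by one form $\Omega$. Its divisor is $N-D$, where $N\ge0$ is disjoint from $D$. The log discrepancy of the pair $(Z,D)$ is nonnegative and vanishes exactly on $S_1$. Since $F^{-m}S_1=S_1$, the Jacobian formula shows that $F^{m*}$ preserves each space $H^0(j(K_Z+D))$. In particular $\Omega$ is an eigenform.

No eigenfunction $f\in K^*$ of $F^{m*}$ can satisfy $w(f)>0$ throughout $S_1$. Indeed, $F^{mn}w(f)$ would be constant in $n$ and comparable to $A(F^{mn}w)$, contradicting \eqref{e:growth}.

This has two consequences. First, $S=S_1$: a second circle would give an eigenform $\Omega'$, and $f=\Omega'/\Omega$ would be such a function. So we may take $m=1$. Second, $h^0(2(K_Z+D))=1$. Indeed, for a section $\phi$, the function $\phi/\Omega^2$ is regular near $D$ and constant on $D$. The sections for which it vanishes on $D$ form an invariant hyperplane. This hyperplane contains no eigenvector, so it is zero.

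A curve having negative intersection with $K_Z+D\sim N$ is a $(-1)$-curve disjoint from $D$. After contracting such curves, $N$ is nef. If $N\ne0$, then $\chi(\cO_N)=-N^2\le0$, so $h^1(\cO_N)\ge1$. Since $Z$ is rational, this would give
\[
h^0(K_Z+D+N)=h^1(\cO_D)+h^1(\cO_N)\ge2,
\]
a contradiction. So $D$ is an anticanonical cycle.

By~\cite[Proposition~1.3]{GHK}, after blowing up nodes of the cycle, such a pair is obtained from a toric pair by blowing up smooth points of the boundary. In the resulting coordinates, $\Omega$ is a multiple of $\Omega_0$ and $S$ is the circle of monomial valuations. As $F$ has no periodic point on $S$, it preserves the orientation. Its determinant in (M) is therefore $d$, and $F^*\Omega_0=d\,\Omega_0$.
\end{proof}

\section{Degree growth}
\subsection{Finite rank perturbations}
For $t>0$, let $\cM_t$ be the ring of convergent power series that extend meromorphically to a neighborhood of $\{|z|\le t\}$. Subtracting principal parts shows that $\sum a_nz^n\in\cM_t$ if and only if $a_n$ is an exponential polynomial up to $O(\rho^n)$ for some $\rho<1/t$.

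Let $V$ be a vector space with a given set of linear forms. Call an endomorphism $T$ of $V$ \emph{$t$-regular} if $\sum\ell(T^nu)z^n\in\cM_t$ for every $u\in V$ and every given form $\ell$.

\begin{lem}\label{l:rank}
Suppose $T'=T+\sum_{i=1}^N\ell_i(\cdot)u_i$, where the $\ell_i$ are among the given forms. If $T$ is $t$-regular, so is $T'$.
\end{lem}
\begin{proof}
Let $\mathcal R=\sum T^nz^n$ and $\mathcal R'=\sum T'^nz^n$. As formal series,
\[
\ell(\mathcal R'u)=\ell(\mathcal Ru)+z\sum_i\ell(\mathcal Ru_i)\,\ell_i(\mathcal R'u).
\]
Taking $\ell=\ell_1,\dots,\ell_N$ gives a linear system over $\cM_t$ whose determinant equals $1$ at $z=0$. Hence $\ell_i(\mathcal R'u)\in\cM_t$, and the identity gives the result for all $\ell$.
\end{proof}

\begin{prop}\label{p:renewal}
Suppose $\sum F^nv(D)z^n\in\cM_t$ for all divisorial valuations $v$ and all divisors $D$. Then $\sum(F^{n*}\beta\cdot\gamma)z^n\in\cM_t$ for all Cartier classes $\beta,\gamma$.
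\end{prop}
\begin{proof}
Let $V$ be the space of pairs $(\beta,D)$, with $\beta$ a class on $X$ and $D$ a divisor. As given forms take the linear forms in $\beta$ and the divisorial valuations of $D$. By hypothesis, $T(\beta,D)=(0,F^*D)$ is $t$-regular.

Write the Cartier class $F^*\beta$ as $\beta'+D_\beta$, with $\beta'$ a class on $X$ and $D_\beta$ exceptional. Let $C$ range over the curves of $X$ contracted by $F$, viewed as divisors, and put $v_C=F\ord_C$. The operator
\[
T'(\beta,D)=\Bigl(\beta'+\sum_Cv_C(D)[C],\ \ D_\beta+F^*D-\sum_Cv_C(D)\,C\Bigr)
\]
is $t$-regular by Lemma~\ref{l:rank}. It preserves the pairs with $D$ exceptional, and on these it is the pullback of Cartier classes. Finally, intersection with $\gamma$ is a finite combination of the given forms.
\end{proof}

\subsection{Existence of the expansion}
\begin{proof}[Proof of {\upshape (i)$\Rightarrow$(ii)} and of the Complement]
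Suppose first that $X$ has nonnegative Kodaira dimension. We may take $X$ minimal. Then $|mK_X|$ is base point free for some $m\ge1$, and $F^*$ is bijective on $H^0(mK_X)$. Hence $R=0$. By \eqref{e:jac}, every sequence $F^nv(D)$ is bounded. Proposition~\ref{p:renewal} gives the expansion for every $\rho>1$.

Otherwise $X$ is projective and $H^{1,1}_\R(X)$ is spanned by divisors. Choose a countable algebraically closed field $\kk$ over which $X$, $F$, the model carrying $\om$, and divisors spanning its classes are defined. If $F$ is not irrational toric, there is no neutral measure, by Theorem~\ref{t:neutral}. By Theorem~\ref{t:orbit} and \eqref{e:jac}, each sequence $F^nv(D)$ either satisfies a linear recurrence or is $O(\rho^n)$ for some $\rho<\sqrt d$. Proposition~\ref{p:renewal} with $t=d^{-1/2}$ gives (ii). For arbitrary $F$, the first assertion of Theorem~\ref{t:orbit} allows any $t<e_\infty^{-1/2}$, which gives the Complement.

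If $\la_1^2>d$, then by \eqref{e:BFJ} the only pole of $\sum\deg_\om(F^n)z^n$ in $|z|<d^{-1/2}$ is a simple pole at $1/\la_1$. The poles on the circle $|z|=d^{-1/2}$ are simple too. This gives the last formula in the Main Theorem.
\end{proof}

\subsection{Irrational toric maps}\label{s:toric}
\begin{proof}[Proof of {\upshape (ii)$\Rightarrow$(i)}]
Assume (ii), and let $t=d^{-1/2}$. For Cartier classes $\beta,\gamma$, put $a_n=(F^{n*}\beta\cdot\gamma)$ and $b_n=(F^{n*}\gamma\cdot\beta)$. K\"ahler cones are open, so by polarization the generating series of $a_n+b_n$ lies in $\cM_t$. Replacing $\beta$ by $F^*\beta$ gives the same for $a_{n+1}+d\,b_{n-1}$, and hence for $a_{n+1}-d\,a_{n-1}$. Therefore
\begin{equation}\label{e:all}
\sum_n(F^{n*}\beta\cdot\gamma)z^n\in\cM_t\quad\text{for all }\beta,\gamma .
\end{equation}
This property is invariant under bimeromorphic conjugacy.

Suppose now that $X=\P^2$, that $F^*\Omega_0=d\,\Omega_0$, and that $\tau$ has no periodic ray. The monomial valuations are those at which the log discrepancy of $\Omega_0$ vanishes, which is why $F$ preserves them. By (M), each linear piece of $\tau$ has determinant $d$. So these valuations are solitary, and $\tau$ is indeed a homeomorphism.

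The induced circle map has derivative $d/|\tau u|^2$ at a unit vector $u$. By Denjoy's theorem it is conjugate to an irrational rotation. It is thus uniquely ergodic with zero Lyapunov exponent, so
\begin{equation}\label{e:tau}
|\tau^nv|=d^{\,n/2+o(n)}\qquad(v\ne0).
\end{equation}

Let $V$ be the space of divisors whose pushforward to $\P^2$ is supported on the coordinate triangle. Take the divisorial valuations as given forms. For $D\in V$, let $TD$ be the unique divisor in the class of $F^*D$ whose pushforward is a multiple of the line at infinity. By \eqref{e:all}, $T$ is $t$-regular.

Let $C$ range over the finitely many curves of $\P^2$, not in the triangle, for which $F(C)$ is exceptional or a side of the triangle. Let $C^{\mathrm{tor}}$ be the toric divisor that takes the same values as the divisor $C$ on monomial valuations. Put
\[
T'D=F^*D-\sum_C(F\ord_C)(D)\,(C-C^{\mathrm{tor}})\in V.
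\]
Both $TD-F^*D$ and $T'D-F^*D$ are linear in the finitely many coefficients of the pushforward of $F^*D$, and these are divisorial valuations of $D$. So $T'$ is $t$-regular, by Lemma~\ref{l:rank}. For monomial $v$ we have $v(T'D)=(\tau v)(D)$. Hence
\[
\sum_n\varphi(\tau^nv)z^n\in\cM_t
\]
for every nonzero $v\in\Z^2$ and every function $\varphi$ that is piecewise linear on a rational fan.

Choose $\varphi\ne0$ vanishing on an open cone. There is a nontrivial finite combination $\Phi=\sum q_i\,\varphi\circ\tau^i$ with $\Phi(\tau^nv)=O(\rho^n)$ for some $\rho<\sqrt d$. The directions of the $\tau^nv$ are dense, so \eqref{e:tau} forces $\Phi=0$. Thus $\varphi(\tau^nv)$ satisfies a linear recurrence. It vanishes infinitely often. It does not vanish on any infinite arithmetic progression, because every iterate of the circle map is minimal. This contradicts the Skolem--Mahler--Lech theorem, and completes the proof of the Main Theorem.
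\end{proof}

\begin{rmk}
For an irrational toric map we have shown that the expansion fails for some K\"ahler class on some blowup. On every higher model it then fails outside a proper real algebraic subset of the K\"ahler cone, since the condition is linear in $\om\otimes\om$. We have not proved that it fails for every K\"ahler class.
\end{rmk}

\end{document}
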